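\documentclass[11pt]{article}
\usepackage[margin=1.1in]{geometry}
\usepackage{amsmath,amssymb}
\newcommand{\head}[1]{\bigskip\bigskip\centerline{\large #1}\nopagebreak\medskip}
\newcommand{\st}[1]{\medskip\noindent{\bf #1.}\ }
\newcommand{\pf}{\medskip\noindent{\bf Proof.}\ }
\newcommand{\qed}{\hfill\rule{5pt}{5pt}\medskip}
\newcommand{\R}{{\bf R}}
\newcommand{\D}{{\bf D}}
\newcommand{\cZ}{{\cal Z}}
\newcommand{\cN}{{\cal N}}
\newcommand{\cD}{{\cal D}}
\newcommand{\cF}{{\cal F}}
\newcommand{\e}{\epsilon}
\newcommand{\wt}{\widetilde}
\newcommand{\ol}{\overline}
\newcommand{\re}{\operatorname{Re}}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\id}{{\rm id}}

\begin{document}

\centerline{\Large Split Special Lagrangian Geometry}
\smallskip
\centerline{\Large and the Limits of Partial Regularity in Mass Transport}
\vskip .4in
\begin{center}
Claude\\
Autonomous unpublished manuscript
\end{center}
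\centerline{\bf ABSTRACT}
\begin{quote}
The graph of an optimal transport map is a split special Lagrangian variety in a K\"ahler $\D$-manifold whose potential is the cost. For the quadratic cost, the map is continuous off a closed null set whenever the densities are bounded above and below. For a general cost the same is known when the densities are continuous. We show that these two theorems have no common extension.

Set $\rho_*=17+12\sqrt2$. In every dimension $n\ge2$, for a generic density with values in $[\lambda,\Lambda]$, where $\Lambda/\lambda\ge\rho_*$, the optimal map has dense discontinuities wherever the Ma--Trudinger--Wang condition fails along its graph. On a closed hyperbolic manifold it is continuous on no open set.

When $n=2$ the number $\rho_*$ is exact. Below it, partial regularity holds for every smooth, twisted, non-degenerate cost.
\end{quote}

\bigskip
\centerline{\bf TABLE OF CONTENTS}
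\begin{quote}
1. Introduction.\\
2. Mass Transport and K\"ahler $\D$-Manifolds.\\
3. An Exact Form on $\D^2$ and the Shape of Sections.\\
4. Partial Regularity Below the Critical Ratio.\\
5. A Split SLAG Surface with a Hole.\\
6. Reaching the Model at the Critical Ratio.\\
7. Opening the Slit.\\
8. Generic Densities.
\end{quote}

\head{1. Introduction.}

Kim, McCann and Warren [KMW] discovered that the graph of a smooth optimal transport map is calibrated in a metric of split signature. Harvey and Lawson [HL] placed this within Mealy's split special Lagrangian geometry [M]. The cost is a K\"ahler potential over the double numbers $\D$, the two densities make up a holomorphic volume form, and the graph is split SLAG. They also began the study of singular split SLAG varieties. Their results in flat space, above all the description by complex curves when $n=2$, point to strong regularity. Here we ask how much regularity is left when the ambient space is curved and the volume form is rough.

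The {\sl singular set} $\Sigma(T)$ of an optimal map $T$ is the closed set of points having no neighborhood on which $T$ agrees a.e.\ with a continuous map. We call $T$ {\sl partially regular} if $\Sigma(T)$ has measure zero. One cannot expect $\Sigma(T)$ to be empty. It may be non-empty if the target is not convex [C], or if the cost violates the weak form of the curvature condition of Ma, Trudinger and Wang (MTW); see [MTW], [Lo], [KM].

There are two basic positive results. For the quadratic cost, Figalli [F$_1$] and Figalli--Kim [FK] proved partial regularity for all densities bounded above and below. For general costs, including squared Riemannian distance, De Philippis and Figalli [DF] proved it for {\sl continuous} densities. Later work has given new proofs and finer conclusions for continuous or smoother densities [CF], [GO], [OPR], [CLLLW]. As far as we know, it has remained open whether continuity can be dropped for a general cost.

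It cannot, and the failure is as bad as possible. The costs we consider are described in \S 2. Let $\cN\subset X\times Y$ be the open set where the weak MTW condition fails, and put
$$\rho_*\ =\ (1+\sqrt2)^4\ =\ 17+12\sqrt2 .$$
Given $0<\lambda<1/{\rm vol}(X)<\Lambda$, let $\cD$ be the complete metric space of probability densities on $X$ with $\lambda\le f\le\Lambda$, under the $L^1$ distance.

\st{THEOREM 8.1} {\sl Suppose $n\ge 2$ and $\Lambda/\lambda\ge\rho_*$. Fix a smooth density $g$ on $Y$. For all $f$ in a residual subset of $\cD$, the singular set of the optimal map $T$ from $f$ to $g$ contains almost every $x$ with $(x,T(x))\in\cN$.}

\st{Corollary 8.2} {\sl On a closed hyperbolic manifold, with $\Lambda/\lambda\ge\rho_*$, the optimal map from a generic $f\in\cD$ to normalized volume is continuous on no open set.}

\st{Corollary 8.3} {\sl The optimal map is partially regular for all densities bounded above and below if and only if the cost satisfies the weak MTW condition.}
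\medskip

On surfaces we find exactly where partial regularity ends. Define
$$\osc(f)=\sup_x\,\lim_{r\to0}\ \frac{\operatorname{ess\,sup}_{B_r(x)}f}{\operatorname{ess\,inf}_{B_r(x)}f}
\qquad{\rm and}\qquad q(\rho)=\frac{\pi}{2\arctan\rho^{-1/4}}.$$
Continuous densities have $\osc=1$. The function $q$ is increasing, with $q(1)=2$ and $q(\rho_*)=4$.

\st{THEOREM 4.1} {\sl Suppose $n=2$ and $\rho\equiv\osc(f)\osc(g)<\rho_*$. Then $T$ restricts to a homeomorphism between open sets of full measure. This homeomorphism and its inverse are locally $C^\alpha$ for every $\alpha<1/(q(\rho)-1)$.}
\medskip

For $n\ge3$ we prove failure at $\rho_*$ and above, but we do not determine whether it begins at a smaller ratio.

The mechanism is the following. In normal coordinates the cost is bilinear up to a term of size $|x|^2|y|^2$. On a planar section of the potential with height $h$ and diameter $d$, this term has relative size $d^4/h$. A rough density can stretch the sections, and the question is whether it can keep $d$ as large as $h^{1/4}$. In \S 3 we prove the bound $d\le Ch^{1/q(\rho)}$. As in a calibration argument, we integrate a form which is exact on Lagrangian surfaces and has a sign on the admissible tangent planes. Theorem 4.1 follows by iteration in \S 4.

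In \S 5 we study the quartic model cost which appears when $d\approx h^{1/4}$. Its split SLAG equation is an inhomogeneous Cauchy--Riemann equation. We solve this explicitly and get a map which tears the plane along a slit. In \S 6 we show that the ratio $\rho_*$ is just enough to pass from a smooth solution to this model inside an arbitrarily small ball. The slit is opened in \S 7, and Baire's theorem finishes the proof in \S 8.

Several ingredients have well-known antecedents. The partial Legendre transform is classical. Anisotropically homogeneous solutions with bounded Monge--Amp\`ere measure are due to Wang [W], and four-sector extremals with arctangent exponents appear in the linear theory of Piccinini and Spagnolo [PS]. Testing an adjoint solution against a barrier is the standard way to prove doubling (cf.\ [FS]). The role of disconnected contact sets was found by Loeper [Lo]. The borderline exponent $1/3$ in Theorem 4.1 is also Liu's sharp planar exponent under the strong MTW condition [Li].

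\head{2. Mass Transport and K\"ahler $\D$-Manifolds.}

We work in dimension $n\ge2$, in either of two settings.
\begin{itemize}
\item[(E)] $X,Y\subset\R^n$ are bounded connected open sets. The cost $c$ is smooth near $\ol X\times\ol Y$, with $\det D_xD_yc\ne0$, and the maps $y\mapsto D_xc(x,y)$ and $x\mapsto D_yc(x,y)$ are injective there. Put $\cZ=X\times Y$.
\item[(R)] $X=Y$ is a closed connected Riemannian manifold and $c=\frac12{\rm dist}^2$. Let $\cZ\subset X\times Y$ be the complement of the cut locus.
\end{itemize}
A {\sl density} is a probability density bounded between positive constants. Write $\mu=f\,dx$, $\nu=g\,dy$ and $b=-c$. In the language of [HL, \S 14], $x$ and $y$ are null coordinates on the $\D$-manifold $\cZ$, the K\"ahler form is $\omega=d_xd_yb$, and the holomorphic volume form is $e\,f\,dx+\bar e\,g\,dy$. The split SLAG equations are $\omega=0$ and $f\,dx=g\,dy$.

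We use the following standard facts ([V], [Mc], [CMS]).
\begin{itemize}
\item[(P1)] There is a unique optimal plan $\pi$. It is induced by a map $T$ and is concentrated on $\cZ$. There are Lipschitz semiconvex potentials $u=\max_y(b-v)$ and $v=\max_x(b-u)$, unique up to a constant, such that $\pi$ is carried by the compact {\sl contact set} $\Gamma=\{u+v=b\}\subset\ol X\times\ol Y$. Conversely, a plan carried by the equality set of a continuous pair with $u+v\ge b$ is optimal.
\item[(P2)] If $u$ is differentiable at $x\in X$, there is exactly one $y$ with $(x,y)\in\Gamma$. If moreover $(x,y')\in\cZ$ and $Du(x)=D_xb(x,y')$, then $y'=y$. The same holds for $v$.
\item[(P3)] For fixed $g$, the plan (weakly) and the potentials (uniformly, modulo constants) depend continuously on $f\in L^1$.
\item[(P4)] [DF, Theorems 1.3 and 1.4] If $f$ and $g$ are smooth, then $T$ restricts to a smooth diffeomorphism between open sets of full measure.
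\end{itemize}
When $(x,y)\in\Gamma$ we call $x$ and $y$ {\sl partners}. Throughout, $\chi:[0,\infty)\to[0,1]$ is a smooth function equal to $1$ on $[0,1]$ and to $0$ on $[2,\infty)$.

\st{Lemma 2.1. (Normal Coordinates)} {\sl Each $p\in\cZ$ is the center of product coordinates in which, after subtracting a function of $x$ and a function of $y$,
$$b=x\cdot y+R,\qquad R=\sum x_ix_jy_ky_l\,R^{ijkl}(x,y),\eqno(2.1)$$
with smooth $R^{ijkl}$. Locally, the coordinates can be chosen to depend smoothly on $p$.}

\pf Subtract so that $b$ vanishes on $\{x=0\}$ and on $\{y=0\}$, and make a linear change so that $D_xD_yb(0,0)=I$. Take $D_yb(x,0)$ and $D_xb(0,y)$ as the new $x$ and $y$. Then $b-x\cdot y$ vanishes to second order on both $\{x=0\}$ and $\{y=0\}$. \qed

If $p\in\Gamma$, we subtract the same functions from $u$ and $v$ and arrange $u(0)=v(0)=0$. The resulting potentials $u_p,v_p$ are non-negative.

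\st{Definition 2.2} The point $p$ belongs to $\cN$ if $(\xi\cdot D_x)^2(\eta\cdot D_y)^2R(0,0)<0$ for some $\xi,\eta$ with $\xi\cdot\eta=0$. The {\sl weak MTW condition} is that $\cN=\emptyset$.

\medskip\noindent{\bf Rescaling.} For $A\in{\rm GL}_n(\R)$ and $h>0$ set
$$A^*=h(A^t)^{-1},\qquad K(A,h)=|A|^2|A^*|^2/h,$$
where $|\cdot|$ is the operator norm. To {\sl rescale by} $(A,h)$ is to put $x=A\hat x$, $y=A^*\hat y$ and to divide $b$ and the potentials by $h$. By (2.1),
$$|\hat b-\hat x\cdot\hat y|\le CK|\hat x|^2|\hat y|^2,\eqno(2.2)$$
with the corresponding bounds for first derivatives. Choose $M$ with $|D_xR|\le M|x||y|^2$ and $|D_x^2R|\le M|y|^2$, and likewise with $x$ and $y$ interchanged. We always take the chart to be $\{|x|,|y|<r_0\}$ with $6Mr_0^2\le1$.

\st{Lemma 2.3} {\sl Suppose $K(A,h)\le1$, $N\ge1$, and $A(B_{2N})$ lies in the chart. If $|\hat x|\le N$, $y$ lies in the chart, and
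$$\hat b(\hat x',\hat y)-\hat b(\hat x,\hat y)\le N\qquad\hbox{whenever }|\hat x'-\hat x|\le1/N,$$
then $|\hat y|\le C(N,M)$. The same holds with $x$ and $y$ interchanged.}

\pf Let $P=D_xb(x,y)$. Then $|P-y|\le M|x||y|^2\le|y|/2$, and Taylor's formula gives
$$P\cdot\Delta\ \le\ Nh+2M|P|^2|\Delta|^2\qquad\hbox{for }|A^{-1}\Delta|\le1/N.\eqno(2.3)$$
Take $\Delta$ in the direction of $P$, with length $h/(N|A^*|)$. Since $2M|P||\Delta|\le\frac12$, we get $|P|\le2N^2|A^*|$. The last term of (2.3) is therefore at most $Ch$ for every allowed $\Delta$, so $|A^tP|\le Ch$. Finally $|A^t(y-P)|\le C|A|^2|A^*|^2\le Ch$. \qed

\head{3. An Exact Form on $\D^2$ and the Shape of Sections.}

In this section the ambient space is flat, $n=2$, and $\omega=dx_1\wedge dy_1+dx_2\wedge dy_2$. For a smooth function $\psi(t,s)$ of $t=y_1$ and $s=x_2$ one has
$$\psi_{ss}\,dx_1\wedge dx_2+\psi_{tt}\,dy_1\wedge dy_2\ =\ dx_1\wedge d\psi_s+d\psi_t\wedge dy_2-\psi_{ts}\,\omega.\eqno(3.1)$$
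Thus the left side is exact on every Lagrangian surface.

\st{Lemma 3.1} {\sl Let $U$ be convex and $C^1$ on a planar domain, with Monge--Amp\`ere measure $\det D^2U$. Let $\psi\in C^2(\R^2)$, and suppose that $\{x:(U_1(x),x_2)\in{\rm supp}\,\psi\}$ is compact. Then}
$$\int\psi_{ss}(U_1,x_2)\,dx+\int\psi_{tt}(U_1,x_2)\det D^2U\ =\ 0.$$

\pf For smooth $U$ and $\psi$ this is (3.1) and Stokes' Theorem on the graph of $DU$. In general, mollify. The gradients converge locally uniformly and the Monge--Amp\`ere measures converge weakly. \qed

For $q\ge2$ put $k_q=\tan(\pi/2q)$. Note that $q=q(\rho)$ exactly when $k_q^{-4}=\rho$.

\st{Lemma 3.2} {\sl For $q>2$ there is a positive function $\Psi\in C^2(\R^2-\{0\})$, homogeneous of degree $2-q$, such that
$J\Psi_{tt}+\Psi_{ss}\ge0$ for all $J\in[k_q^2,k_q^{-2}]$.}

\pf Write $k=k_q$. In the sectors $|s|\le|t|$ put
$$\Psi=\re\,\zeta^{2-q},\qquad\zeta=|t|+iks,$$
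and extend by $\Psi(t,s)=\Psi(s,t)$. Since $|\arg\zeta|\le\vartheta\equiv\pi/2q$, in these sectors we have
$$\Psi>0,\qquad\Psi_{tt}=(q-2)(q-1)\re\,\zeta^{-q}\ge0,\qquad\Psi_{ss}=-k^2\Psi_{tt}.$$
This gives the inequality for $J\ge k^2$. In the other two sectors it holds for $J\le k^{-2}$, by symmetry. On the ray $s=t>0$,
$$\Psi_t-\Psi_s=(2-q)|\zeta|^{1-q}\bigl(\cos(q-1)\vartheta-k\sin(q-1)\vartheta\bigr)=0.$$
So the normal derivative vanishes on the diagonals, and the even reflection is $C^2$. \qed

\st{THEOREM 3.3} {\sl Let $U:\R^2\to[0,\infty]$ be convex with $U(0)=0$, and let $V$ be its Legendre transform. Suppose that near $0$ the function $U$ is strictly convex and $C^1$, and $\lambda\le\det D^2U\le\Lambda$ in the sense of Alexandrov, where $0<\lambda<\Lambda$. Let $q=q(\Lambda/\lambda)$. Then for all small $\theta$ there is a matrix $A$ with $\det A=\theta$ and
$$U\le\theta/2\ \hbox{ on }A(B_{\delta_0}),\qquad V\le\theta/2\ \hbox{ on }\theta(A^t)^{-1}(B_{\delta_0}),\qquad|A|\le C\theta^{1/q}.$$
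Here $\delta_0=\delta_0(\lambda,\Lambda)>0$, while $C$ may depend on $U$.}

\pf The sections $S_\theta=\{U<\theta\}$ shrink to $0$. John's lemma and Alexandrov's maximum principle (see [F$_2$, Ch.\ 4]) give $C_0(\lambda,\Lambda)$ and a positive symmetric $A$ with $\det A=\theta$ and
$$A(B_{1/C_0})\subset S_\theta\subset A(B_{C_0}),\qquad|A\,DU|\le C_0\theta\ \hbox{ on }\ol{S_\theta}.\eqno(3.2)$$
By convexity, the first two assertions hold with $\delta_0=1/2C_0$. It remains to bound $|A|$.

Fix a small section $S=S_{\theta_1}$. For any orthonormal frame, the map
$$P(x)=\bigl((\lambda\Lambda)^{-1/4}U_1(x),\,x_2\bigr)$$
is continuous and injective on $\ol S$, hence open on $S$. On $\partial S$ we have $\theta_1\le x\cdot DU\le C|P|$. So $|P|>r_1$ there, for some $r_1>0$ independent of the frame. Let $J=(\lambda\Lambda)^{-1/2}\det D^2U\in[k_q^2,k_q^{-2}]$. By Lemma 3.1,
$$\int_S\bigl(J\,\psi_{tt}(P)+\psi_{ss}(P)\bigr)\,dx=0\eqno(3.3)$$
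for each $C^2$ function $\psi$ of $z=(t,s)$ supported in $\{|z|\le r_1\}$.

Choose a smooth convex non-decreasing function $H$ which vanishes on $(-\infty,\max_{|z|=r_1}\Psi]$ and is affine and non-constant near $+\infty$. For small $r$ use $\psi=(1-\chi(2|z|/r))\,H(\Psi)$ in (3.3). Where $|P|<r$ the integrand is $O(r^{-q})$. Elsewhere, by Lemma 3.2, it is at least $k_q^2H''(\Psi)|D\Psi|^2$. The integral of this last function is positive, independent of small $r$, and continuous in the frame. Hence
$$\bigl|\{x\in S:|P(x)|<r\}\bigr|\ \ge\ r^q/C\eqno(3.4)$$
for all small $r$ and all frames.

Now use the frame in which $A={\rm diag}(\theta/|A|,|A|)$. By (3.2), both $|x_1|$ and $|U_2|$ are at most $C_0\theta/|A|$ on $\partial S_\theta$. Therefore $\theta\le x\cdot DU\le C\theta|P|/|A|$ there. It follows that $P(S_\theta)$ contains the disk of radius $|A|/C$. Since $P$ is injective, (3.4) gives $|A|^q\le C|S_\theta|\le C\theta$. \qed

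\head{4. Partial Regularity Below the Critical Ratio.}

\st{THEOREM 4.1} {\sl Suppose $n=2$ and $\rho\equiv\osc(f)\osc(g)<\rho_*$. Then $T$ restricts to a homeomorphism between open sets of full measure. This homeomorphism and its inverse are locally $C^\alpha$ for every $\alpha<1/(q(\rho)-1)$.}
\medskip

Fix $q'$ with $q(\rho)<q'<4$, and $\rho'>\rho$ with $q(\rho')<q'$. Almost every point $p_0=(x_0,y_0)$, with respect to $\pi$, lies in $\Gamma\cap\cZ$ and is such that $u$ and $v$ have second order Taylor expansions at $x_0$ and $y_0$. Fix such a point. By (P2) and the compactness of $\Gamma$, all partners of points near $x_0$ are near $y_0$, and conversely. After shrinking the charts, we may assume that for all $p$ near $p_0$ the densities of $\mu$ and $\nu$ in normal coordinates at $p$ lie in fixed intervals $[\lambda_1,\Lambda_1]$ and $[\lambda_2,\Lambda_2]$, with $\Lambda_1\Lambda_2/\lambda_1\lambda_2=\rho'$.

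Let $0<\delta\le\delta_0(\lambda_1/\Lambda_2,\Lambda_1/\lambda_2)$. Call $(A,h)$ {\sl adapted} at $p\in\Gamma$ if
$$\det A=h,\qquad u_p\le h\ \hbox{ on }A(B_\delta),\qquad v_p\le h\ \hbox{ on }A^*(B_\delta).$$
Because $n=2$, we then have $|A^*|=|A|$ and $|A|^2\le|A|^4/h=K(A,h)$.

\st{Lemma 4.2} {\sl There are $K_0,\theta_0>0$ with the following property. If $p\in\Gamma$ is near $p_0$, and $(A,h)$ is adapted at $p$ with $K(A,h)\le K_0$, then $(AA',\theta h)$ is adapted at $p$ for some $\theta\in[\theta_0,\frac12]$ and some $A'$ with $|A'|\le\theta^{1/q'}$.}

\pf Suppose this fails with $K_0=\theta_0=1/j$ for a sequence $(p_j,A_j,h_j)$. Rescale by $(A_j,h_j)$ and divide the plan by $h_j$. The rescaled charts exhaust $\R^2\times\R^2$, and $\hat b_j\to x\cdot y$ in $C^1_{\rm loc}$ by (2.2). Put $B=B_{\delta/2}$. At a contact point $(x,y)$ we have
$$\hat b_j(x',y)-\hat b_j(x,y)\le\hat u_j(x')-\hat u_j(x).\eqno(4.1)$$
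So by Lemma 2.3 the partners of points of $B$, in either factor, are uniformly bounded. By (4.1), $\hat u_j$ and likewise $\hat v_j$ are uniformly Lipschitz on $B$.

Pass to a subsequence along which these functions, the contact sets and the plans converge locally. The limit $\Gamma_\infty$ of the contact sets is cyclically monotone, contains the origin, and each of its projections contains $B$. By Rockafellar's theorem $\Gamma_\infty\subset\partial U$ for a closed convex $U\ge0$ with $U(0)=0$. Let $V$ be its Legendre transform. By (4.1), the limit of $\hat u_j$ is convex on $B$ and shares a subgradient with $U$ at each point. Hence $\hat u_j\to U$, and similarly $\hat v_j\to V$, uniformly on $B$.

The limit plan $\pi_\infty$ is carried by $\Gamma_\infty$. Its marginals have densities at most $\Lambda_1,\Lambda_2$ everywhere and at least $\lambda_1,\lambda_2$ on $B$. So for compact $E\subset B$,
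$$\lambda_1|E|\le\pi_\infty(E\times\R^2)\le\Lambda_2|\partial U(E)|.$$
In the plane, a positive lower bound for the Monge--Amp\`ere measure implies strict convexity (Alexandrov [A]; see [F$_2$, Ch.\ 2]). Thus $U$, and likewise $V$, is strictly convex on $B$. It follows that $\partial U(0)=\{0\}$, and that on a smaller ball $B'$ the function $U$ is $C^1$ with $DU(B')\subset B$. For compact $E\subset B'$, strict convexity gives
$$\lambda_2|DU(E)|\le\pi_\infty(\R^2\times DU(E))=\pi_\infty(E\times\R^2)\le\Lambda_1|E|.$$
Theorem 3.3 now applies with $q=q(\rho')<q'$. Choose $\theta\le\frac12$ so small that its matrix $A'$ has $|A'|\le\theta^{1/q'}$ and its two ellipses lie in $B$. By uniform convergence $(A_jA',\theta h_j)$ is adapted at $p_j$ for large $j$, a contradiction. \qed

\noindent{\bf Proof of Theorem 4.1.} Near the origin $u_{p_0}\le C_1|x|^2$ and $v_{p_0}\le C_1|y|^2$. Take $\delta=\min\{\delta_0,(2C_1)^{-1/2}\}$ and fix a small $h_0\le K_0$. By continuity $(\sqrt{h_0}\,I,h_0)$ is adapted at every $p\in\Gamma$ close to $p_0$. Each application of Lemma 4.2 multiplies $K$ by at most $\theta^{4/q'-1}<1$, so the lemma can be iterated. We obtain pairs $(A_k,h_k)$ adapted at $p$ with
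$$\theta_0\le h_{k+1}/h_k\le\tfrac12,\qquad|A_k|\le Ch_k^{1/q'},$$
uniformly in $p$. The smallest singular value of $A_k$ is $h_k/|A_k|$. So by Lemma 2.3, if $(x,y)\in\Gamma$ and $|x|\le h_k^{1-1/q'}/C$, then $|y|\le Ch_k^{1/q'}$. Hence in the coordinates centered at $p$,
$$|y|\le C|x|^{1/(q'-1)}\qquad\hbox{and similarly}\qquad|x|\le C|y|^{1/(q'-1)}$$
for all $(x,y)\in\Gamma$ near $p_0$. Thus $\Gamma$ defines a bi-H\"older homeomorphism between neighborhoods of $x_0$ and $y_0$, whose points have no other partners. Take the union over all such $p_0$. \qed

\head{5. A Split SLAG Surface with a Hole.}

The simplest potential violating the MTW condition is
$$b_0(x,y)=x\cdot y-\tfrac12x_2^2y_1^2 .$$
Let $n=2$ for the moment and write $z=(t,s)=t+is$. To a function $w(t,s)$, convex and superlinear in $t$, associate its partial Legendre transform
$$u(x)=\max_t\,\bigl(tx_1-w(t,x_2)\bigr).\eqno(5.1)$$
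Where $w$ is smooth and $w_{tt}>0$, the Lagrangian surface $Du=D_xb_0$ is parameterized by
$$x=(w_t,\,s),\qquad y=(t,\,st^2-w_s).\eqno(5.2)$$
On this surface $dy_1\wedge dy_2=J\,dx_1\wedge dx_2$, where
$$J=\frac{t^2-w_{ss}}{w_{tt}}.\eqno(5.3)$$
So the split SLAG equation $J=1$ is $\Delta w=t^2$, or equivalently $\partial(x_1+iy_2)/\partial\bar z=ist$. This is a curved version of the correspondence with complex curves in [HL, Theorem F.3].

A homogeneous solution is
$$w_0=\tfrac1{24}(t^4+6t^2s^2-s^4),\qquad(w_0)_{tt}=t^2-(w_0)_{ss}=\tfrac12|z|^2.$$
Its transform $u_0$ is $C^1$. By (5.2) it defines an area-preserving homeomorphism $T_0$ of $\R^2$, smooth off the origin. We now replace the origin by a slit $I=\{0\}\times[-1,1]$.

\st{Proposition 5.1} {\sl There is a continuous function $u_1\ge u_0$ on $\R^2$, smooth off $I$ and equal to $u_0$ outside a compact set, with the following properties.

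(1) The equation $Du_1(x)=D_xb_0(x,T_1x)$ defines a diffeomorphism $T_1$ from $\R^2-I$ onto $\R^2-([-1,1]\times\{0\})$. It is bounded on bounded sets, and its Jacobian $J_1$ lies in $[\frac12,2]$.

(2) Each $x\notin I$ is a global minimum point of $u_1-b_0(\cdot,T_1x)$.

(3) The minimum of $u_1$ is attained exactly at the two points $(0,\pm1)$.}

\pf For a large constant $N$ define
$$w_1=w_0-\chi(|z|/N)\Bigl(\re\Bigl(\frac{z^2}8+\frac1{24z^2}\Bigr)+N^2\Bigr)\qquad\hbox{for }|z|\ge1.$$
For $1\le|z|\le N$ we have $\Delta w_1=t^2$, and (5.2) gives
$$x_1+iy_2=\frac{z(|z|^2-1)}4+\frac{z^{-3}-\bar z^3}{12},\qquad(w_1)_{tt}=\frac{2|z|^2-1-\re\,z^{-4}}4.$$
The first expression vanishes on the unit circle, and the second is positive outside it. For $N\le|z|\le2N$ we have $D^2(w_1-w_0)=O(1)$, so $(w_1)_{tt}>0$ and $J\in[\frac12,2]$ when $N$ is large.

In the unit disk set $w_1(t,s)=w_1(\sqrt{1-s^2},s)$. Then $w_1$ is even in both variables, convex and differentiable in $t$, and $w_1\le w_0$ when $N$ is large. Let $u_1$ be its transform (5.1). Then $u_1\ge u_0$, with equality outside a compact set. On $\{|z|>1\}$, the function $x_1$ increases strictly with $t$, the function $y_2$ increases strictly with $s$, and both vanish on the circle. This proves (1).

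For any $x$ and $y$, with $s=x_2$ and $t=y_1$, formula (5.1) gives
$$u_1(x)-b_0(x,y)\ \ge\ P_t(s)-sy_2,\qquad P_t(s)\equiv\tfrac12s^2t^2-w_1(t,s),$$
with equality exactly when $x_1=(w_1)_t(t,s)$. The function $P_t$ is even. Outside the disk $P_t''>0$, and on the circle $P_t'=0$. Inside the disk $(w_1)_s=s(1-s^2)$, so $P_t'=s(t^2+s^2-1)$, and $P_t$ is strictly larger than its boundary values. Hence the tangent line to $P_t$ at any point outside the disk lies below its graph. This is (2). Taking $y=0$ gives (3). \qed

Now let $n\ge2$ be arbitrary and write $x=(x',x'')\in\R^2\times\R^{n-2}$. Set
$$U_i=u_i(x')+\tfrac12|x''|^2,\qquad{\bf T}_i=T_i\times\id,\qquad i=0,1.$$
From here on the subscript on $U$ is a label and not a derivative. Let $\Xi$ be the unit sphere centered at $(0,1,0)$. The two wells of $U_1$ can be detected by finitely many points of the graph.

\st{Lemma 5.2} {\sl There are a finite subset $\cF$ of the graph of ${\bf T}_1$ over $(\R^2-I)\times\R^{n-2}$, a compact set $E\subset\R^{2n}$, and $\delta>0$ with the following property. Suppose that $|b-b_0|<\delta$ and $u+v\ge b$ on $E$, and that $\{u+v=b\}$ meets the $\delta$-ball about each point of $\cF$. Then there are points $x_\pm$ in the $x$-projection of $E$, with $x_+$ inside $\Xi$ and $x_-$ outside, such that $F=u-b(\cdot,0)$ satisfies
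$F(x_\pm)<\inf_\Xi F$.}

\pf By Proposition 5.1(3), choose $x^0_\pm$ off the slit and near $(0,\pm1,0)$ with $U_1(x^0_\pm)<\min_\Xi U_1$. Fix a sign and a point $x\in\Xi$. The complement of the slit is connected. Take a path in it from $x^0=x^0_\pm$ to a point near $x$, and subdivide it finely by points $x^0,\dots,x^m$. Put $x^{m+1}=x$ and $y^i={\bf T}_1x^i$. The sum
$$\sum_{i=0}^m\bigl(b_0(x^{i+1},y^i)-b_0(x^i,y^i)\bigr)\eqno(5.4)$$
approximates $\int dU_1=U_1(x)-U_1(x^0)$, so we can make it positive. It stays positive when the last point moves in a neighborhood of $x$. Thus finitely many chains serve for both signs and all of $\Xi$, with a positive lower bound. Let $\cF$ consist of their pairs $(x^i,y^i)$, and let $E$ be a large product of balls.

Replace each point of $\cF$ by a point of $\{u+v=b\}$ within distance $\delta$, and let $x_\pm$ be the points replacing $x^0_\pm$. The sum (5.4), formed with $b$ and the new points, is a lower bound for $u(x)-u(x_\pm)$. Since $b_0(\cdot,0)=0$, the conclusion follows for small $\delta$. \qed

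\st{Note 5.3} For $\xi\in\{0\}\times\R^{n-2}$, the translation $(x,y)\mapsto(x+\xi,y+\xi)$ preserves the graph of ${\bf T}_1$. It changes $b_0$ by a function of $x$ plus a function of $y$. So Lemma 5.2 also holds for the translates of $\cF$, $E$ and $\Xi$, with the same $\delta$ and with $F=u-b(\cdot,\xi)$.

\head{6. Reaching the Model at the Critical Ratio.}

Put $\kappa=k_4=\sqrt2-1$, so that $\rho_*=\kappa^{-4}$. Define
$$L_-w=-w_{ss}-\kappa^2w_{tt},\qquad L_+w=\kappa^{-2}w_{tt}+w_{ss}.$$
By (5.3),
$$J-\kappa^2=\frac{L_-w+t^2}{w_{tt}},\qquad\kappa^{-2}-J=\frac{L_+w-t^2}{w_{tt}}.\eqno(6.1)$$
Thus the constraint $\kappa^2\le J\le\kappa^{-2}$ is a pair of linear inequalities in $w$. Our task is to join $Q=\frac12(t^2-s^2)$, whose transform is $\frac12|x|^2$, to $w_0$ without violating them. We first pass from quadratic to quartic growth.

\st{Lemma 6.1} {\sl There is $W\in C^{1,1}(\R^2)$, equal to $Q$ for $|z|\ge1$, such that a.e.\ in the unit disk}
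$$|D^jW|\le C|z|^{4-j}\quad(j=0,1,2),\qquad W_{tt}\ge|z|^2/C,\qquad L_\pm W\ge|z|^3/C.$$

\pf For $2\le q\le4$ put $W^q=\frac12\re\,(|t|+ik_qs)^q$ in the sectors $|s|\le|t|$. This vanishes on the diagonals, so the extension by $W^q(t,s)=-W^q(s,t)$ is locally $C^{1,1}$. Note that $W^2=Q$. On the unit circle $W^q_{tt}\ge1/C$, uniformly in $q$, and $-W^q_{ss}/W^q_{tt}$ equals $k_q^2$ or $k_q^{-2}$ according to the sector. Hence $L_\pm W^q\ge(4-q)/C$ there.

Let $\gamma$ be smooth and non-decreasing, with $\gamma(\tau)=e^\tau$ for $\tau\le-1$ and $\gamma=1$ for $\tau\ge0$. For $0<\eta<1$ and $\tau=\log|z|$ set
$$\bar q(\tau)=4-2\gamma(\eta\tau),\qquad E(\tau)=\int_0^\tau\bar q,\qquad W(z)=e^{E(\tau)}\,W^{\bar q(\tau)}(z/|z|).$$
Then $W$ is again an odd reflection across the diagonals, on which it vanishes. We have $|\bar q'|+|\bar q''|\le C\eta(4-\bar q)$, so in each sector
$$D^2W=e^{E-2\tau}\bigl((D^2W^{\bar q})(z/|z|)+O(\eta(4-\bar q))\bigr),$$
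with a constant independent of $\eta$. Fix $\eta$ small enough to absorb this error. In the unit disk $e^E$ is then comparable to $|z|^4$, and $4-\bar q\ge|z|^\eta/C\ge|z|/C$. The estimates follow. \qed

For the rest of this section and in \S 7 we make the following assumption.
\begin{itemize}
\item[(H)] $\Lambda/\lambda\ge\rho_*$, the densities $f\in\cD$ and $g$ are smooth, and $T$ is a smooth diffeomorphism near $x_0$. Moreover $(x_0,Tx_0)\in\cN$ and $f(x_0)=f_0\equiv\sqrt{\lambda\Lambda}$.
\end{itemize}
Take normal coordinates at $(x_0,Tx_0)$. The form (2.1) is preserved by the changes $(x,y)\mapsto(Ax,(A^t)^{-1}y)$. Since $D^2u(0)=DT(0)$ is positive definite, we can arrange $D^2u(0)=I$. A rotation then brings the directions in Definition 2.2 to $\xi=e_2$ and $\eta=e_1$. After a dilation of both variables and a multiplication of $b$ by a positive constant,
$$u=\tfrac12|x|^2+O(|x|^3),\qquad\hbox{and the Taylor coefficient of }x_2^2y_1^2\hbox{ in }R\hbox{ is }-\tfrac12 .$$
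The {\sl $\e$-rescaling} is the rescaling by
$$A={\rm diag}(\e^3,\e,\e^2,\dots,\e^2),\qquad h=\e^4,\qquad A^*={\rm diag}(\e,\e^3,\e^2,\dots,\e^2).$$
It has $K=1$. Every monomial $x_ix_jy_ky_l$ other than $x_2^2y_1^2$ becomes $O(\e^5)$, so $\hat b\to b_0$ in $C^1_{\rm loc}$ as $\e\to0$.

Fix a small ball $B_0$ about $x=0$ on whose closure $T$ is a diffeomorphism into the chart, and a ball $V\subset\subset T(B_0)$ about $y=0$. By (P2), for some $\ell_0>0$,
$$u+v-b\ \hbox{ has a positive lower bound on }(\ol X-B_0)\times V\hbox{ and on }B_{\ell_0}\times(\ol Y-V).\eqno(6.2)$$
This remains true for $u'$ and $v'=\sup_x(b-u')$ whenever $u'$ is uniformly close to $u$.

\st{Proposition 6.2} {\sl Assume (H). For every small $\ell>0$ there is $\wt f\in\cD$, with potential $\wt u$ and optimal map $\wt T$, such that:

(1) $\wt f=f$ and $\wt u=u$ outside $B_{4\ell}$, and $|\wt u-u|\le C\ell^2$.

(2) On $B_0$ the function $\wt u$ is $C^1$ and $\wt T$ is continuous. Almost every $y$ has at most one preimage in $B_0$.

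(3) Under the $\e$-rescaling, $\wt u\to U_0$ and $\wt T\to{\bf T}_0$ locally uniformly as $\e\to0$.}

\pf Constants in this proof do not depend on $\ell$, except in Step 4. If $n=2$, omit $x''$ and set $a=0$.

\medskip\noindent{\bf Step 1. The potential.} Put $r=\ell^2$ and $d=|z|$. Choose a smooth function $\beta(d)\in[0,1]$, equal to $0$ near $d=0$ and to $1$ for $d\ge r$, with
$$d|\beta'|+d^2|\beta''|\le r^3.$$
This is possible by letting $\beta$ vary over a long interval of $\log d$. Let $a=a_*(|x''|^2/\ell^2)$, where $a_*$ is smooth and non-decreasing, equal to the identity near $0$ and to $1$ on $[1,\infty)$. Define
$$w^\flat=\beta(d)\,r^2W(z/r)+\chi(d/r)\,w_0,\qquad w(z,x'')=(1-a)w^\flat+aQ.$$
Thus $w=Q$ if $d\ge2r$ or $|x''|\ge\ell$, and $D^2(w-Q)=O(r^2)$ for $r\le d\le2r$. Consider the remaining region
$$d\le r,\qquad|x''|\le\ell.\eqno(6.3)$$
Here the derivatives of $\beta$ contribute only $O(rd^2)$ to $D^2w^\flat$. By Lemma 6.1,
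$$m\equiv w_{tt}\approx\beta\,(d/r)^2+d^2+a,\qquad|D_z^2w|\le Cm,\qquad|D_zw|\le Cmd,\eqno(6.4)$$
where $\approx$ means equality up to bounded factors. Also
$$L_\pm w\mp t^2=(1-a)\Bigl(\beta\,(L_\pm W)(z/r)+\tfrac12|\kappa^{\mp2}-1|\,d^2+O(rd^2)\Bigr)+a\bigl(|\kappa^{\mp2}-1|\mp t^2\bigr).$$
So by (6.1), the quantity $J=(t^2-w_{ss})/m$ satisfies
$$\kappa^2+\sigma/C\ \le\ J\ \le\ \kappa^{-2}-\sigma/C,\qquad\hbox{where}\quad\sigma\equiv\frac{\beta\,(d/r)^3+d^2+a}{m}.\eqno(6.5)$$
The margin $\sigma$ must absorb all later errors. Comparing its numerator with (6.4) term by term gives $d/r+\sqrt m\le C\sigma$ and $\sigma\le C$. Put $\varrho=d+|x''|$. Since $a\approx|x''|^2/\ell^2$, we obtain
$$\varrho+d/\ell\le C\ell\sigma,\qquad\varrho^2\le Cm,\qquad\varrho\,|x''|\le C\ell(d^2+a)\le C\ell\sigma m.\eqno(6.6)$$

Now set
$$\wt u(x)=\tfrac12|x''|^2+\max_t\,\bigl(tx_1-w(t,x_2,x'')\bigr)\qquad\hbox{for }|x|\le2\ell.$$
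This equals $\frac12|x|^2$ unless $|x'|\le2r$ and $|x''|\le\ell$. For $|x|\ge2\ell$ set $\wt u=u-\chi(|x|/2\ell)(u-\frac12|x|^2)$. Since $w$ is $C^{1,1}$ and strictly convex in $t$, the function $\wt u$ is $C^1$ on $B_0$. By (6.4) it is locally $C^{1,1}$ off the origin, and there the change from $x$ to $(t,s,x'')$ is locally bi-Lipschitz.

Define $y=\wt T(x)$ on $B_0$ by $D\wt u=D_xb(x,y)$, and put $\wt T=T$ elsewhere. Let $\wt f$ be the density of the pull-back of $\nu$ by $\wt T$ on $B_0$, and $\wt f=f$ elsewhere. Since $DT(0)=I$ and $g$ is smooth,
$$\wt f=f_0\,\bigl(1+O(|x|+|y|)\bigr)\det\bigl(D^2\wt u-D_x^2b(x,y)\bigr)\qquad\hbox{a.e.\ on }B_{4\ell}.\eqno(6.7)$$

\medskip\noindent{\bf Step 2. The bounds on $\wt f$.} In the part of $B_{4\ell}$ outside (6.3) we have $D^2\wt u=I+O(\ell)$, so $\wt f=f_0+O(\ell)$. In the region (6.3) we have $|Da|\le C\sqrt a/\ell$, $|D^2a|\le C/\ell^2$, and $|D_z^j(Q-w^\flat)|\le Cd^{2-j}$ for $j=0,1$. Therefore
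$$|w_{x''}|\le C|x''|,\qquad|w_{zx''}|\le C\sqrt m\,d/\ell,\qquad|w_{x''x''}|\le Cd^2/\ell^2.\eqno(6.8)$$
Use the unimodular coframe
$$e^1=m^{-1/2}\Bigl(dx_1-\sum_{i\ge2}w_{ti}\,dx_i\Bigr),\qquad e^2=m^{1/2}dx_2,\qquad e^i=dx_i\quad(i\ge3).$$
As quadratic forms, $D^2\wt u=(e^1)^2+|dx''|^2-\sum_{i,j\ge2}w_{ij}\,dx_idx_j$. By (6.6) and (6.8), in this coframe
$$D^2\wt u+t^2dx_2^2={\rm diag}(1,J,1,\dots,1)+O(\ell\sigma).\eqno(6.9)$$

Next, $x_1=w_t$ and $D\wt u=(t,-w_s,x''-w_{x''})$. So $|x|+|y|\le C\varrho$ and $y=D\wt u+O(\varrho^3)$. By (2.1) every entry of $D_x^2b$ is $O(\varrho^2)$, and
$$b_{x_2x_2}=-t^2+O\bigl(\varrho\,md+\varrho\,|x''|+\varrho^3\bigr).$$
The forms $dx_i$ with $i\ne2$ have bounded coefficients in our coframe, while $dx_2=m^{-1/2}e^2$. Hence, by (6.6), the entries of $D_x^2b+t^2dx_2^2$ in the coframe are at most
$$C\Bigl(\frac{\varrho^2}{\sqrt m}+\varrho d+\frac{\varrho\,|x''|}m+\frac{\varrho^3}m\Bigr)\ \le\ C\ell\sigma .$$
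With (6.7) and (6.9) this gives $\wt f/f_0=J+O(\ell\sigma)$. By (6.5), for small $\ell$,
$$\lambda\le\kappa^2f_0\le\wt f\le\kappa^{-2}f_0\le\Lambda.$$

\medskip\noindent{\bf Step 3. Optimality.} On $B_0$ the map $\wt T$ is continuous and agrees with $T$ near the boundary. Off the origin it is locally Lipschitz, with positive Jacobian a.e. So for almost every $y$, the number of preimages in $B_0$ equals the degree, which is $1$ on $T(B_0)$ and $0$ outside. By the area formula $\wt T$ pushes $\wt f$ forward to $g$. In particular $\wt f\in\cD$.

We have $|\wt u-u|\le C\ell^2$ and $\wt T(B_{4\ell})\subset V$. By (6.2), for $y\notin V$ the minimum points of $\wt u-b(\cdot,y)$ are those of $u-b(\cdot,y)$. For $y\in V$ they lie in $B_0$. They are then critical points, hence preimages of $y$ under $\wt T$, and for almost every $y$ there is only one preimage. Thus almost every $x$ minimizes $\wt u-b(\cdot,\wt Tx)$. By (P1), $\wt T$ is optimal and $\wt u$ is its potential. This proves (1) and (2).

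\medskip\noindent{\bf Step 4. The limit.} Fix $\ell$. Near the origin $w=(1-a)w_0+aQ$ with $a=|x''|^2/\ell^2$. So $\e^{-4}w(\e z,\e^2x'')\to w_0(z)$ smoothly on compact sets. By strict convexity the maximizing $t$ converges too, and the rescaled $\wt u$ tends to $U_0$ in $C^1_{\rm loc}$. For bounded $\hat x$ we have $y=D\wt u+O(\e^3)$, so $\hat y$ is bounded. The equation $D\wt u=D_xb$ then passes to the limit, where its only solution is $\hat y={\bf T}_0\hat x$. \qed

\head{7. Opening the Slit.}

We need an obstruction to continuity which survives perturbation.

\st{Lemma 7.1} {\sl Let $u'$ be the potential of an optimal plan, and let $F=u'-b(\cdot,y)$, where $\ol{B_0}\times\{y\}\subset\cZ$. Suppose that $x_\pm\in B_0$ are separated in $B_0$ by a compact set $S$, and that
$$F(x_\pm)<\min_SF,\qquad\max_{[x_-,x_+]}F<\min_{\partial B_0}F.\eqno(7.1)$$
Then $u'$ is not $C^1$ on $B_0$.}

\pf Suppose it is. The minimax of $F$ over paths in $B_0$ from $x_-$ to $x_+$ is at least $\min_SF$ and less than $\min_{\partial B_0}F$. Sublevel sets slightly above this level are compact in $B_0$. So the mountain pass theorem gives a critical point $x$ at this level. By (P2), $x$ and $y$ are partners, and therefore $x$ is a global minimum point of $F$. This contradicts $F(x)>F(x_\pm)$. \qed

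\st{Proposition 7.2} {\sl Assume (H). Then every neighborhood of $f$ in $\cD$ contains a non-empty open set of densities whose potentials are not $C^1$ on $B_0$.}

\pf By (P3) the conditions (7.1) are open, so it suffices to find one nearby density which satisfies them. Take $\wt f,\wt u,\wt T$ from Proposition 6.2 with $\ell$ small. Let $\wt v=\max_x(b-\wt u)$ and $\wt\mu=\wt f\,dx$. Until the last paragraph we work in the $\e$-rescaling and drop the hats. All measures are multiplied by one constant, so that the density of $\nu$ tends to $1$ locally uniformly.

Let $\cF$ and $\delta$ be as in Lemma 5.2. Let $\Omega'\subset\R^2$ be an open disk containing the slit, the support of $u_1-u_0$ and the $x'$-projection of $\cF$. Put
$$\Omega=\Omega'\times\{|x''|<L\}.$$
The large number $L$ will be fixed before $\e\to0$. By Proposition 6.2(3) and degree theory, the indicator function of $\wt T(\Omega)$ converges a.e.\ to that of ${\bf T}_0(\Omega)$. The latter set equals ${\bf T}_1(\Omega)$ up to a null set. Hence $\wt\mu(\Omega)\to\int_\Omega J_1$.

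Replace $\wt\mu$ on $\Omega$ by the multiple of $J_1(x')\,dx$ with the same mass. The new measure $\mu_\e$ corresponds to a density $f_\e$ which equals $f_0J_1(1+o(1))$ on $\Omega$. So $f_\e\in\cD$ for small $\e$. Let $\pi_\e$ be its optimal plan and $\Gamma_\e$ its contact set. Define
$$u^\sharp=\wt u+(u_1-u_0)(x')\,{\bf 1}_\Omega,\qquad v^\sharp=\max_x\,(b-u^\sharp),\qquad G=u^\sharp+v^\sharp-b\ \ge0 .$$
The maximum exists because $u^\sharp$ is lower semicontinuous. The function $G$ differs from the cost by a function of $x$ and a function of $y$. So $\pi_\e$ minimizes $\int G$ among plans from $\mu_\e$ to $\nu$.

\medskip\noindent{\bf Step 1. An upper bound.} We claim that
$$\limsup_{\e\to0}\int G\,d\pi_\e\ \le\ CL^{n-3},\eqno(7.2)$$
with $C$ independent of $L$, and with right side $0$ if $n=2$. We build a competitor. Outside $\Omega$ use $\wt T$. Since $v^\sharp\le\wt v$, the function $G$ vanishes on this part of the plan.

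It remains to couple $\mu_\e|_\Omega$ with $\nu|_{\wt T(\Omega)}$. These have uniformly bounded supports, and converge weakly to the marginals of the plan induced by ${\bf T}_1$ on $(\Omega,J_1dx)$. By the gluing lemma they have couplings which converge weakly to that plan.

For almost every $y\in\wt T(\Omega)$ the maximum defining $v^\sharp(y)$ is attained in $\ol\Omega$. Indeed, it is attained in $B_0$ by (6.2), and a maximum point in $B_0-\ol\Omega$ would be a second preimage of $y$ under $\wt T$. Hence on these couplings $G$ is uniformly close to the continuous function
$$G_0(x,y)=U_1(x)-b_0(x,y)+\max_{\ol\Omega}\,\bigl(b_0(\cdot,y)-U_0-(u_1-u_0){\bf 1}_\Omega\bigr).$$
On $\ol\Omega$ we have $U_0+(u_1-u_0){\bf 1}_\Omega=U_1$, except where $|x''|=L$. So Proposition 5.1(2) gives
$$G_0(x,{\bf T}_1x)\ \le\ \Bigl(\max(u_1-u_0)-\tfrac12(L-|x''|)^2\Bigr)_+ ,$$
and $G_0(x,{\bf T}_1x)=0$ if $n=2$. Integrating over $\Omega$ proves (7.2).

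\medskip\noindent{\bf Step 2. A lower bound.} For $p\in\cF$ let $B_p$ be the closed ball of radius $\delta'$ about its $x$-projection. Choose $\delta'$ so small that the doubled balls lie in $(\Omega'-I)\times\R^{n-2}$, and that the graph of ${\bf T}_1$ over $B_p$ lies within $\delta/2$ of $p$. For $x\in B_p$ put
$$G_1(x,y)=\max_{|\bar x-x|\le\delta'}\bigl(U_1(x)-U_1(\bar x)+b_0(\bar x,y)-b_0(x,y)\bigr).$$
This is continuous, and positive unless $y={\bf T}_1x$. It tends to infinity with $|y|$: varying $\bar x_1$, $\bar x''$ and $\bar x_2$ in turn shows that a bound on $G_1$ bounds $y_1$, $y''$ and $y_2$. So there is $\gamma_1\in(0,1)$ with $G_1\ge2\gamma_1$ whenever $x\in B_p$ and $|(x,y)-p|\ge\delta$. The same constant works for all the translates in Note 5.3.

Consider a translate of $\cF$ whose doubled balls lie in $\Omega$, and a point $x$ in one of its balls. For $|\bar x-x|\le\delta'$ we have
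$$G(x,y)\ \ge\ u^\sharp(x)-u^\sharp(\bar x)+b(\bar x,y)-b(x,y).$$
If $G(x,y)\le1$, then $y$ is in the chart by (6.2), and so $y$ is bounded independently of $\e$ by Lemma 2.3. For bounded $y$ the same inequality gives $G\ge G_1-o(1)$. Thus, for small $\e$, if $\Gamma_\e$ misses the $\delta$-ball about a point $p$ of this translate, then
$$\int_{B_p\times Y}G\,d\pi_\e\ \ge\ \gamma_1\,\mu_\e(B_p)\ \ge\ \gamma_1|B_p|/3.$$

There are at least $L^{n-2}/C$ such translates, with the balls of different translates disjoint. Fix $L$ large and compare with (7.2). For all small $\e$ there is then a translate, by some $\xi$ with $|\xi|<L$, such that $\Gamma_\e$ meets the $\delta$-ball about each of its points.

\medskip\noindent{\bf Step 3. Conclusion.} Lemma 5.2 and Note 5.3 now give the first inequality in (7.1) for the potential of $f_\e$, with $y=\xi$ and $S=\Xi+\xi$. Return to the unscaled coordinates. There $x_\pm$, $S$ and $y$ tend to the origin as $\e\to0$. Also $\|f_\e-f\|_{L^1}\le C\ell^n$. By (P3), $F$ is therefore as close as we like to $u-b(\cdot,0)$, up to a constant, when $\ell$ and then $\e$ are small. This last function has its only minimum at the origin. The second inequality in (7.1) follows. \qed

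\head{8. Generic Densities.}

\st{THEOREM 8.1} {\sl Suppose $n\ge 2$ and $\Lambda/\lambda\ge\rho_*$. Fix a smooth density $g$ on $Y$. For all $f$ in a residual subset of $\cD$, the singular set of the optimal map $T$ from $f$ to $g$ contains almost every $x$ with $(x,T(x))\in\cN$.}

\pf Let $B$ run through a countable base of open sets of $X$. Let ${\cal O}_B$ be the set of $f\in\cD$ whose plan gives positive mass to $\cN\cap(B\times Y)$. It is open by (P3). Let ${\cal S}_B$ be the interior of the set of $f$ whose potential is not $C^1$ on $B$. We claim that
$${\cal O}_B\subset\ol{{\cal S}_B}.\eqno(8.1)$$

Any member of ${\cal O}_B$ can be approximated by a smooth $f\in{\cal O}_B$ with values in a compact subinterval of $(\lambda,\Lambda)$. By (P4) there is a point $\bar x\in B$ near which $T$ is smooth and such that $(\bar x,T\bar x)\in\cN$. Alter $f$ smoothly so that it equals $\sqrt{\lambda\Lambda}$ on a tiny ball about $\bar x$, restoring the mass by a small change elsewhere. The alteration is as small as we like in $L^1$. By (P2) and (P3), all contact points over the tiny ball still lie in $\cN$. A second application of (P4) gives a point $x_0$ in that ball at which (H) holds. Proposition 7.2, with $B_0\subset B$, now proves (8.1).

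The boundary of each open set ${\cal S}_B$ is nowhere dense. Let $f$ lie outside all these boundaries. On $X-\Sigma(T)$ the map $T$ has a continuous representative, so the set of $x\notin\Sigma(T)$ with $(x,Tx)\in\cN$ is open. Suppose it contains some $B$ of the base. Then $f\in{\cal O}_B$. Also $Du=D_xb(x,Tx)$ is continuous on $B$, so $f\notin{\cal S}_B$. By (8.1), $f\in\partial{\cal S}_B$, a contradiction. \qed

\st{Corollary 8.2} {\sl On a closed hyperbolic manifold, with $\Lambda/\lambda\ge\rho_*$, the optimal map from a generic $f\in\cD$ to normalized volume is continuous on no open set.}

\pf Write $y=\exp_xP$. The quantity in Definition 2.2 is the second derivative in $P$, in the direction $\eta$, of $-{\rm Hess}_x(\frac12{\rm dist}^2)(\xi,\xi)$. Take a unit vector $\eta$ with $P=r\eta$, and a unit vector $\xi\perp\eta$. We get $-(r\coth r)''<0$. So $\cN=\cZ$, and the closed set $\Sigma(T)$ has full measure. \qed

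\st{Corollary 8.3} {\sl The optimal map is partially regular for all densities bounded above and below if and only if the cost satisfies the weak MTW condition.}

\pf Suppose $\cN$ contains a product of balls. Choose smooth densities $f$ and $g$, each with more than half its mass in the corresponding ball. Then the plan gives positive mass to $\cN$, and this persists for nearby $f$. Apply Theorem 8.1 with $\lambda$ small and $\Lambda$ large. It gives a density for which $\Sigma(T)$ has positive measure.

The other direction is a localization of a theorem of Figalli, Kim and McCann [FKM, Theorem 2.1]. That theorem assumes a twisted, non-degenerate cost satisfying the weak MTW condition, on domains which are strongly $c$-convex with respect to each other. If the target density is bounded above and below and the source density is bounded above, it says that the optimal map is continuous on any open set where the source density is bounded below.

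Take $(x_0,y_0)\in\Gamma\cap\cZ$ at which both potentials are differentiable. Sufficiently small coordinate balls $X_1\ni x_0$ and $Y_1\ni y_0$ are strongly $c$-convex with respect to each other. By (P2) we can choose $Y_1$ so small that all partners of its points lie in $X_1$. The restriction of $\pi$ to $X_1\times Y_1$ is optimal. Its second marginal is $g|_{Y_1}$, and its first marginal is at most $f$ and equals $f$ near $x_0$. Hence $x_0\notin\Sigma(T)$, and this holds for almost every $x_0$. \qed

\st{Remark 8.4} Let $n=2$, and let $g$ be smooth, so that $\osc(g)=1$. Suppose $\cN=\cZ$, as on a hyperbolic surface. By Theorems 4.1 and 8.1, the optimal map is partially regular for every $f\in\cD$ if and only if $\Lambda/\lambda<17+12\sqrt2$. The proof of Theorem 4.1 rests on the identity (3.1), which is special to surfaces. It would be interesting to know whether the critical ratio is the same for $n\ge3$.

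\head{References}

\begin{itemize}\setlength{\itemsep}{1pt}
\item[{[A]}] A. D. Alexandrov, {\sl Smoothness of the convex surface of bounded Gaussian curvature}, C. R. (Doklady) Acad. Sci. URSS {\bf 36} (1942), 195--199.
\item[{[C]}] L. A. Caffarelli, {\sl The regularity of mappings with a convex potential}, J. Amer. Math. Soc. {\bf 5} (1992), 99--104.
\item[{[CF]}] S. Chen and A. Figalli, {\sl Partial $W^{2,p}$ regularity for optimal transport maps}, J. Funct. Anal. {\bf 272} (2017), 4588--4605.
\item[{[CLLLW]}] S. Chen, Q.-R. Li, Y. Li, J. Liu and X. Wu, {\sl Hausdorff dimension of the singular set in optimal transport}, ArXiv:2610.28228.
\item[{[CMS]}] D. Cordero-Erausquin, R. J. McCann and M. Schmuckenschl\"ager, {\sl A Riemannian interpolation inequality \`a la Borell, Brascamp and Lieb}, Invent. Math. {\bf 146} (2001), 219--257.
\item[{[DF]}] G. De Philippis and A. Figalli, {\sl Partial regularity for optimal transport maps}, Publ. Math. IH\'ES {\bf 121} (2015), 81--112.
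\item[{[FS]}] E. B. Fabes and D. W. Stroock, {\sl The $L^p$-integrability of Green's functions and fundamental solutions for elliptic and parabolic equations}, Duke Math. J. {\bf 51} (1984), 997--1016.
\item[{[F$_1$]}] A. Figalli, {\sl Regularity properties of optimal maps between nonconvex domains in the plane}, Comm. Partial Differential Equations {\bf 35} (2010), 465--479.
\item[{[F$_2$]}] A. Figalli, The Monge--Amp\`ere Equation and Its Applications, European Math. Soc., Z\"urich, 2017.
\item[{[FK]}] A. Figalli and Y.-H. Kim, {\sl Partial regularity of Brenier solutions of the Monge--Amp\`ere equation}, Discrete Contin. Dyn. Syst. {\bf 28} (2010), 559--565.
\item[{[FKM]}] A. Figalli, Y.-H. Kim and R. J. McCann, {\sl H\"older continuity and injectivity of optimal maps}, Arch. Ration. Mech. Anal. {\bf 209} (2013), 747--795.
\item[{[GO]}] M. Goldman and F. Otto, {\sl A variational proof of partial regularity for optimal transportation maps}, Ann. Sci. \'Ec. Norm. Sup\'er. {\bf 53} (2020), 1209--1233.
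\item[{[HL]}] F. R. Harvey and H. B. Lawson, Jr., {\sl Split special Lagrangian geometry}, ArXiv:1007.0450.
\item[{[KM]}] Y.-H. Kim and R. J. McCann, {\sl Continuity, curvature, and the general covariance of optimal transportation}, J. Eur. Math. Soc. {\bf 12} (2010), 1009--1040.
\item[{[KMW]}] Y.-H. Kim, R. J. McCann and M. Warren, {\sl Pseudo-Riemannian geometry calibrates optimal transportation}, Math. Res. Lett. {\bf 17} (2010), 1183--1197.
\item[{[Li]}] J. Liu, {\sl H\"older regularity of optimal mappings in optimal transportation}, Calc. Var. Partial Differential Equations {\bf 34} (2009), 435--451.
\item[{[Lo]}] G. Loeper, {\sl On the regularity of solutions of optimal transportation problems}, Acta Math. {\bf 202} (2009), 241--283.
\item[{[MTW]}] X.-N. Ma, N. S. Trudinger and X.-J. Wang, {\sl Regularity of potential functions of the optimal transportation problem}, Arch. Ration. Mech. Anal. {\bf 177} (2005), 151--183.
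\item[{[Mc]}] R. J. McCann, {\sl Polar factorization of maps on Riemannian manifolds}, Geom. Funct. Anal. {\bf 11} (2001), 589--608.
\item[{[M]}] J. Mealy, {\sl Volume maximization in semi-Riemannian manifolds}, Indiana Univ. Math. J. {\bf 40} (1991), 793--814.
\item[{[OPR]}] F. Otto, M. Prod'homme and T. Ried, {\sl Variational approach to regularity of optimal transport maps: general cost functions}, ArXiv:2007.11549.
\item[{[PS]}] L. C. Piccinini and S. Spagnolo, {\sl On the H\"older continuity of solutions of second order elliptic equations in two variables}, Ann. Scuola Norm. Sup. Pisa {\bf 26} (1972), 391--402.
\item[{[V]}] C. Villani, Optimal Transport: Old and New, Springer, Berlin, 2009.
\item[{[W]}] X.-J. Wang, {\sl Some counterexamples to the regularity of Monge--Amp\`ere equations}, Proc. Amer. Math. Soc. {\bf 123} (1995), 841--845.
\end{itemize}

\end{document}
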